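# Constant Hessian determinants in four variables and the plane Jacobian conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give normal forms for all complex polynomials in four variables with constant Hessian determinant. For determinant zero, this solves a problem of de Bondt. For nonzero determinant, it shows that the four-dimensional Hessian conjecture is equivalent to the plane Jacobian conjecture.

## 1. Introduction

### Previous results

**Determinant zero.** Gordan and Noether [GN] classified forms with vanishing Hessian determinant in at most five variables. For arbitrary polynomials, de Bondt and van den Essen [BE] treated at most three variables. They also treated four variables under the extra hypothesis that the last three rows of the Hessian are dependent. De Bondt asked whether this hypothesis can always be arranged by a linear change of coordinates. In Hessian rank three, the question is whether the closure of the gradient image is always a cylinder ([B2, Problem 1], [B3, §1.1]).

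**Nonzero determinant.** A *Keller map* is a polynomial map with nonzero constant Jacobian determinant. The Jacobian conjecture $\mathrm{JC}_n$ says that Keller maps of $\mathbb C^n$ are polynomial automorphisms. The Hessian conjecture $\mathrm{HC}_n$ is the same statement for gradient maps.

$\mathrm{HC}_n$ holds for $n\le3$, by Dillen [D] and de Bondt [B1]. Alpöge refuted $\mathrm{JC}_3$ in 2026, and Meng and Yang [MY] then refuted $\mathrm{HC}_n$ for $n\ge5$. As they record, this leaves two open statements, $\mathrm{JC}_2$ and $\mathrm{HC}_4$, linked only by Meng's implication $\mathrm{HC}_4\Rightarrow\mathrm{JC}_2$ [M].

Ni [N] proved $\mathrm{HC}_4$ in degree at most four. Liu [L] proved it for real polynomials with Lorentzian Hessian in degree at most five, and for several special Lorentzian classes of arbitrary degree.

### New results

**Theorem A.** *A polynomial $f\in\mathbb C[x_1,\dots,x_4]$ satisfies $\det\operatorname{Hess}f=0$ if and only if, in suitable linear coordinates, it has one of the following forms, with $g$ a polynomial.*

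- (a) $f=g(x_1,x_2,x_3)+cx_4$, *with $c\in\mathbb C$.*
- (b) $f=g(x_1,x_2)+x_3P+x_4Q$, *with $P,Q\in\mathbb C[x_1,x_2]$ algebraically dependent.*
- (c) $f=g(x_1,U\cdot z)+V\cdot z$, *where $z=(x_2,x_3,x_4)$, $U,V\in\mathbb C[x_1]^3$, and the entries of $U$ have no common zero.*

*If the Hessian has generic rank three, then the closure of $\nabla f(\mathbb C^4)$ is a cylinder.*

**Theorem B.** *A polynomial $\phi\in\mathbb C[x_1,\dots,x_4]$ satisfies $\det\operatorname{Hess}\phi\in\mathbb C^\times$ if and only if, in suitable linear coordinates, it has one of the following forms.*

- (I) $\phi=(x_1+c)x_4+\psi(x_1,x_2,x_3)$, *with $c\in\mathbb C$ and $\det\operatorname{Hess}_{x_2,x_3}\psi\in\mathbb C^\times$.*
- (II) $\phi=g(x_1,x_2)+x_3P(x_1,x_2)+x_4Q(x_1,x_2)$, *with $(P,Q)$ a Keller map.*

**Theorem C.**

1. *$\mathrm{HC}_4$ is equivalent to $\mathrm{JC}_2$. More precisely, $\mathrm{HC}_4$ holds for all $\phi$ of degree at most $d+1$ if and only if $\mathrm{JC}_2$ holds for all maps of degree at most $d$.*
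2. *Let $k$ be a field of characteristic zero, and let $\phi\in k[x_1,\dots,x_4]$ satisfy $\det\operatorname{Hess}\phi\in k^\times$. If the quadratic part of $\phi$ has no totally isotropic plane over $k$, then $\nabla\phi$ is a polynomial automorphism. This applies whenever the determinant is not a square in $k$.*

We do not decide $\mathrm{JC}_2$ itself, but its known cases now transfer. Moh's bound [Mo] gives $\mathrm{HC}_4$ through degree $101$. The preprint [GGHV] shows that a counterexample to $\mathrm{JC}_2$ has degree at least $108$, which gives $\mathrm{HC}_4$ through degree $108$. Part 2 includes the real Lorentzian case in every degree.

### Method

Liu looks for a *constant pivot*, a constant vector $v\ne0$ with $D_v^2\phi$ constant, and detects it through a weighted leading part with nonsingular Hessian [L, §§2 and 3.1]. The weight method goes back to de Bondt [B1], who also showed that a fixed system of positive weights does not suffice in four variables.

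We allow weights of both signs, in a frame that varies from point to point. Theorem A and invariant theory show that such a frame always exists. We choose an optimal one and show that optimality restricts its derivatives. Part of the frame must then be constant, which gives a pivot.

The expansion of the determinant along the kernel lines in Section 3 is adapted from [L, §6].

## 2. Preliminaries

Put $K=\mathbb C(x_1,\dots,x_4)$. For $v\in K^4$, write $D_v=\sum v_j\partial_j$. Derivations act on vectors coordinatewise. We use the following published results.

**(T1)** ([BE]; see also [B1, Theorem 2.4].) Let $k$ have characteristic zero, and let $h\in k[z_1,\dots,z_n]$ satisfy $\det\operatorname{Hess}h=0$. Up to a linear change of variables over $k$ and terms of degree at most one:

- if $n=2$, then $h\in k[z_1]$;
- if $n=3$, then $h\in k[z_1,z_2]$ or $h=a_1(z_1)+a_2(z_1)z_2+a_3(z_1)z_3$.

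Consequently, if $n=3$ and the Hessian has rank at most one, we may take $h\in k[z_1]$.

**(T2)** (Generalized Lüroth theorem [S, Chapter 1].) A field between $\mathbb C$ and $K$ of transcendence degree one equals $\mathbb C(s)$ for some $s$.

Write $s=u/v$ with $u,v$ coprime polynomials, and let $c$ be an indeterminate. By Gauss's lemma, $u-cv$ divides every $E\in\mathbb C[x,c]$ with $E(x,s)=0$.

**(T3)** ([MFK, Chapter 1, §2].) Let $W$ be a complex representation of $\mathrm{SL}_4$, and let $\pi:W\to\mathbb C^r$ be given by generators of the invariant ring. Then $\pi$ sends closed invariant sets to closed sets, and disjoint closed invariant sets to disjoint sets.

**(T4)** (Kempf [Km, Theorems 3.4 and 4.2].) Let $S\subset W$ be representations of $\mathrm{SL}_4$ over a field $k$ of characteristic zero. Let $\Phi\in W\setminus S$ be a $k$-point whose orbit closure over $\bar k$ meets $S$.

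Consider the nontrivial one-parameter subgroups $\lambda$ over $\bar k$ for which $\lim_{\tau\to0}\lambda(\tau)\Phi$ exists. Let $m(\lambda)$ be the order of vanishing of $\lambda(\tau)\Phi$ modulo $S$ at $\tau=0$. Let $\|\lambda\|$ be the Euclidean norm of the four weights of $\lambda$. Then $m(\lambda)/\|\lambda\|$ has a positive maximum, attained by some $\lambda$ defined over $k$.

We also need two elementary lemmas.

**Lemma 1.** *Let $\ell=(\ell_1,\dots,\ell_4)$ be a nonconstant covector over $K$ with one coordinate equal to $1$. Suppose that the differentials of $\ell_1,\dots,\ell_4$ and of $\ell(x)=\sum\ell_ix_i$ span a space of dimension at most one. Then*
$$\ell=\ell^0+\sigma\ell^1,$$
*where $\ell^0,\ell^1$ are independent constant covectors and $\sigma\in K\setminus\mathbb C$. If $\eta\in K^4$ satisfies $\ell(\eta)=0$ and $\ell(\partial_j\eta)=0$ for all $j$, then $\ell^0(\eta)=\ell^1(\eta)=0$.*

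*Proof.* By (T2), the five functions generate a field $\mathbb C(s)$, with $s=u/v$. So $(\ell_1,\dots,\ell_4,-\ell(x))$ is proportional to $\gamma(s)$, where $\gamma\in\mathbb C[c]^5$ has entries without a common factor.

The polynomial $E=\sum_{i\le4}\gamma_i(c)x_i+\gamma_5(c)$ has degree one in $x$ and no nonconstant factor in $\mathbb C[c]$. It is therefore irreducible. Since $E(x,s)=0$, it is a constant multiple of $u-cv$. Hence $\gamma$ has degree at most one, and $\ell$ lies in the $K$-span of two constant covectors.

Choose these covectors so that the distinguished coordinate is $1$ in $\ell^0$ and $0$ in $\ell^1$. This gives the first claim. Differentiating $\ell(\eta)=0$ gives $(\partial_j\sigma)\ell^1(\eta)=0$ for all $j$, which gives the second. ∎

**Lemma 2.** *Let $F(y,t)$ be holomorphic near a point of $\mathbb C^m\times\mathbb C$, with $\operatorname{Hess}_yF$ invertible and $\det\operatorname{Hess}F\equiv0$. In the local coordinates $(p,t)$, where $p=\nabla_yF$, there are holomorphic functions $a(p),b(p)$ with*
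$$y=\nabla a(p)+t\nabla b(p),\qquad \nabla F=(p,-b(p)).$$

*Proof.* The map $\nabla F$ has rank $m$, so its last component is a function $-b(p)$ of the others. Then $d(p\cdot y-F)=y\cdot dp+b(p)\,dt$. Hence $p\cdot y-F=a(p)+tb(p)$. Differentiate in $p$. ∎

## 3. Vanishing Hessians

**Proposition 3.** *Let $f\in\mathbb C[x_1,\dots,x_4]$ satisfy $\det\operatorname{Hess}f=0$. Then some nonzero $\eta\in K^4$ in the kernel of $\operatorname{Hess}f$ is annihilated by a nonzero constant covector.*

*Proof.* This is clear if the kernel has dimension at least two, so assume the Hessian has rank three. Some principal $3\times3$ minor is nonzero, so we may write $x=(y,t)$ with $\operatorname{Hess}_yf$ invertible over $K$. Let $\eta\in K^4$ be the kernel vector with last coordinate $1$.

Apply Lemma 2 near a general point. The gradient of $f$ is constant on each line $p=\text{const}$, so
$$\eta=(\nabla b(p),1),\qquad x=(\nabla a(p),0)+t\eta .$$
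The identity
$$(\nabla_yf)\bigl(\nabla a(p)+t\nabla b(p),\,t\bigr)=p \tag{1}$$
is polynomial in $t$, so it holds for every $t\in\mathbb C$.

Put $A=\operatorname{Hess}a$ and $B=\operatorname{Hess}b$. Differentiating (1) in $p$ shows that $A+tB$ is invertible for every $t\in\mathbb C$. Hence
$$\det(A+tB)=\det A\ne0. \tag{2}$$
In particular, $\det B=0$.

Let $M$ be the Jacobian matrix of $\eta$ with respect to $x$. Then $\operatorname{rank}M=\operatorname{rank}B\le2$. Since $\eta$ is constant along its own lines and $\partial p/\partial y=(A+tB)^{-1}$, we have
$$M\eta=0,\qquad \operatorname{tr}M=\operatorname{tr}\bigl(B(A+tB)^{-1}\bigr)=0. \tag{3}$$
The last equality is the logarithmic derivative of (2). If $M=0$, then $\eta$ is constant and we are done.

**Rank one.** This case is known (see [B2] and [L, §6.3]), and we include a short proof. By (T2), $\eta=\gamma(s)$ with $s=u/v$ and $\gamma\in\mathbb C(c)^4$. Then $M=\gamma'(s)\otimes ds$, and (3) gives
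$$ds(\gamma(s))=ds(\gamma'(s))=0.$$
These equations persist when we clear the denominators of $\gamma$, so take $\gamma\in\mathbb C[c]^4$.

Since $v\,ds=du-s\,dv$, the polynomials $D_{\gamma(c)}(u-cv)$ and $D_{\gamma'(c)}(u-cv)$ vanish at $c=s$. They are divisible by $u-cv$ and have smaller degree in $x$, so both are zero. Differentiating the first in $c$ gives $D_{\gamma(c)}v=0$, and then $D_{\gamma(c)}u=0$. As $s$ is nonconstant, the vectors $\gamma(c)$, $c\in\mathbb C$, do not span $\mathbb C^4$. This proves the claim.

**Rank two.** After permuting the $y_i$ and shrinking the domain, the upper left $2\times2$ block of $B$ is invertible. Write $p=(p',\lambda)$ and apply Lemma 2 to $b$. We obtain local coordinates $(q,\lambda)\in\mathbb C^2\times\mathbb C$ on $p$-space and functions $\alpha(q),\beta(q)$ with
$$p'=\nabla\alpha(q)+\lambda\nabla\beta(q),\qquad \eta=(q,-\beta(q),1).$$
From now on $\partial_\lambda$ is taken at fixed $q$. Put
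$$C_1=\operatorname{Hess}\beta,\qquad C=\operatorname{Hess}\alpha+\lambda C_1=\partial p'/\partial q .$$
The matrix $C$ is invertible. Write $\nabla_pa=(X,X_3)$ with $X\in\mathbb C^2$, and put $\xi=\partial_\lambda X$.

Use the basis $\partial_{q_1}p,\ \partial_{q_2}p,\ \partial_\lambda p$. The first two vectors are the columns of $C$ followed by a zero, and the third is $(\nabla\beta,1)$. In this basis, the bilinear form $A+tB$ has matrix
$$\begin{pmatrix}A'+tC&C\xi\\ \xi^{\mathsf T}C&\partial_\lambda^2a\end{pmatrix},$$
with $A'$ independent of $t$. By (2), its determinant is nonzero and independent of $t$. The coefficients of $t^2$, $t$ and $1$ give, in turn,
$$\partial_\lambda^2a=0,\qquad \xi^{\mathsf T}C\xi=0,\qquad \xi\ne0. \tag{4}$$

Write $a=h_0(q)+\lambda h(q)$. The chain rule gives
$$CX=\nabla h_0+\lambda\nabla h,\qquad \nabla\beta\cdot X+X_3=h. \tag{5}$$
Differentiating the first equation once and twice in $\lambda$ gives
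$$C\xi+C_1X=\nabla h,\qquad C\,\partial_\lambda\xi+2C_1\xi=0. \tag{6}$$
Therefore
$$0=\partial_\lambda(\xi^{\mathsf T}C\xi)=\xi^{\mathsf T}C_1\xi+2\xi^{\mathsf T}C\,\partial_\lambda\xi=-3\,\xi^{\mathsf T}C_1\xi ,$$
and so $\xi^{\mathsf T}C\,\partial_\lambda\xi=0$. An isotropic line of a nondegenerate binary form is its own orthogonal complement. Thus $\partial_\lambda\xi$ is proportional to $\xi$, and the direction of $\xi$ is independent of $\lambda$.

Now fix $q$. By (5),
$$\nabla_pa=Y_0+\tau(\lambda)Y_1$$
for constant vectors $Y_0,Y_1$ and a nonconstant rational function $\tau$. The third component of (1) at $t=0$ reads $R(\tau(\lambda))=\lambda$ for a polynomial $R$. Degrees of rational functions multiply under composition, so $R$ has degree one and $\tau$ is affine. Hence $\partial_\lambda\xi=0$. Equations (4) and (6) now give
$$C_1\xi=0,\qquad \xi\cdot\nabla h=0. \tag{7}$$

Consider the covector
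$$\ell=(\nabla\beta,\ 1,\ \beta-q\cdot\nabla\beta).$$
It annihilates $\eta$ and the image of $M$, which together span a three-dimensional space. Its third coordinate is $1$, so these conditions determine it. Its entries are therefore rational functions of $x$.

By (5), $\ell(x)=h(q)$. So the entries of $\ell$ and the function $\ell(x)$ depend only on $q\in\mathbb C^2$. By (7), they are all killed by the nonzero derivation $\xi\cdot\nabla_q$. Their differentials therefore span a space of dimension at most one.

If $\ell$ is constant, it is the required covector. Otherwise Lemma 1 supplies one. ∎

**Proof of Theorem A.** In each listed form, some partial derivatives are algebraically dependent, so the Hessian determinant vanishes. For (c), note that $\nabla_zf$ is a function of just $x_1$ and $U\cdot z$.

Conversely, choose coordinates in which the vector $\eta$ of Proposition 3 has first coordinate zero. The last three rows of $\operatorname{Hess}f$ are then dependent over $K$. So the closure $Z$ of the image of $\nabla_zf:\mathbb C^4\to\mathbb C^3$ is irreducible of dimension at most two. In particular, $\operatorname{Hess}_zf$ has rank at most two.

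Suppose this rank is at most one. By (T1) over $\mathbb C(x_1)$, the polynomial $f$ has the shape (c), with coefficients rational in $x_1$ and $U\ne0$. Rescale $U$ to have polynomial entries without a common zero. It is then the first row of a matrix $L\in\mathrm{GL}_3(\mathbb C[x_1])$. In the variables $w=Lz$, we have
$$f=G(w_1)+c_2w_2+c_3w_3 .$$
All coefficients here lie in $\mathbb C[x_1]$, because $f\in\mathbb C[x_1][w]$. This is (c).

Suppose the rank is two. For a general fixed value of $x_1$, the image of $z\mapsto\nabla_zf$ is dense in $Z$. By (T1), after a constant linear change of $z$, the last two components of this map satisfy a nontrivial polynomial relation. The relation holds on all of $Z$. Hence the closure $\Gamma$ of the image of $(\partial_3f,\partial_4f):\mathbb C^4\to\mathbb C^2$ is irreducible of dimension at most one.

If $\operatorname{Hess}_{x_3,x_4}f=0$, we obtain (b). Otherwise this matrix has rank one. For general fixed $(x_1,x_2)$, the image of $(\partial_3f,\partial_4f)$ is then dense in $\Gamma$, and it lies in a line by (T1). So $\Gamma$ is a line, and $D_vf$ is constant for some constant $v\neq0$. This is (a).

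Finally, suppose the Hessian has rank three. Let $R$ be an irreducible equation of the closure of the gradient image. The vector $(\nabla R)(\nabla f)$ spans the kernel of the Hessian. By Proposition 3, $D_vR$ vanishes on $\{R=0\}$ for some constant $v\ne0$. Comparing degrees gives $D_vR=0$, so this hypersurface is a cylinder. ∎

**Corollary 4.** *If $f\in\mathbb C[x_1,\dots,x_4]$ has no terms of degree below two and $\det\operatorname{Hess}f=0$, then $0$ lies in the closure of the $\mathrm{SL}_4$-orbit of $f$.*

*Proof.* It suffices to find linear coordinates, and integer weights with sum zero, for which every monomial of $f$ has positive weight.

In case (a), use $(1,1,1,-3)$.

In case (b), $P(0)=Q(0)=0$, and the linear parts of $P,Q$ are dependent. After a linear change of $x_3,x_4$, the polynomial $Q$ has no linear part. Use $(2,2,-1,-3)$.

In case (c), arrange that $U(0)\cdot z=x_2$. Every monomial of $f$ then lies in $\mathbb C[x_1,x_2,x_1x_3,x_1x_4]$. Use $(3,1,-2,-2)$. ∎

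## 4. Degeneration to a quadratic form

Write $\phi_k$ for the homogeneous part of $\phi$ of degree $k$.

**Proposition 5.** *Let $\phi=\phi_2+\dots+\phi_d\in\mathbb C[x_1,\dots,x_4]$ satisfy $\det\operatorname{Hess}\phi=\kappa\in\mathbb C^\times$. Then the Zariski closure of the $\mathrm{SL}_4$-orbit of $\phi$ contains a quadratic form.*

*Proof.* Let $W$ be the space of polynomials with terms only in degrees $2,\dots,d$. Let $\mathcal X\subset W$ consist of those with constant Hessian determinant, zero included. This is a closed invariant cone.

Take $\pi=(I_1,\dots,I_r)$ as in (T3), with $I_j$ homogeneous of degree $d_j>0$. The function $\delta(f)=\det(\operatorname{Hess}f)(0)$ is invariant, so it is a polynomial in the $I_j$.

For $\tau\in\mathbb C$, put $\phi^\tau=\sum_k\tau^{k-2}\phi_k$. For $\tau\ne0$ this equals $\tau^{-2}\phi(\tau x)$, so every $\phi^\tau$ has Hessian determinant $\kappa$. We claim that the polynomial curve $\tau\mapsto\pi(\phi^\tau)$ is constant.

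If not, then
$$\rho(\tau):=\max_j|I_j(\phi^\tau)|^{1/d_j}\longrightarrow\infty\qquad(\tau\to\infty).$$
The points $\pi(\phi^\tau/\rho(\tau))$ lie in $\pi(\mathcal X)$ and in the compact set $\{\max_j|y_j|^{1/d_j}=1\}$. Since $\pi(\mathcal X)$ is closed, along some sequence $\tau\to\infty$ they converge to a point $\pi(f)\ne0$ with $f\in\mathcal X$. Moreover,
$$\delta(f)=\lim\kappa/\rho(\tau)^4=0 .$$
As $f\in\mathcal X$, its Hessian determinant vanishes identically. Corollary 4 gives $\pi(f)=0$, a contradiction.

Thus $\pi(\phi)=\pi(\phi_2)$. By (T3), the orbit closure of $\phi$ meets the closed invariant set of quadratic forms. ∎

## 5. An optimal moving frame

Fix $\phi$ of degree $d\ge3$ with $\det\operatorname{Hess}\phi\in\mathbb C^\times$. For $k\ge2$, let $T_k$ be its $k$-th derivative, viewed as a symmetric $k$-linear form on $K^4$ and on $\bar K^4$. Put $m_2=0$, and $m_k=1$ for $k\ge3$.

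A *weighted frame* is a basis $e_1,\dots,e_4$ of $\bar K^4$, together with rational weights $w_1,\dots,w_4$ of sum zero. For $J=(j_1,\dots,j_k)$, write
$$w(J)=\sum_\nu w_{j_\nu},\qquad T_k(e_J)=T_k(e_{j_1},\dots,e_{j_k}).$$
Call the frame *admissible* if, for all $k\ge2$,
$$T_k(e_J)=0\quad\text{whenever}\quad w(J)<m_k. \tag{8}$$

**Lemma 6.** *There is an admissible frame with all $e_i\in K^4$ that minimizes $\sum w_i^2$ among all admissible frames. After reordering, its weights are*
$$(a,b,-b,-a),\qquad a\ge b\ge0,\quad a>0.$$

*Proof.* Consider
$$\Phi(z)=\sum_{k\ge2}\frac{T_k(z,\dots,z)}{k!}\in K[z_1,\dots,z_4].$$
It differs from $\phi(x+z)$ by an affine function of $z$, so its Hessian determinant in $z$ is a nonzero constant.

The field $\bar K$ is abstractly isomorphic to $\mathbb C$, since it is algebraically closed, of characteristic zero, and of the same cardinality. Proposition 5 therefore applies to $\Phi$ over $\bar K$. So (T4) applies over $K$, with $S$ the space of quadratic forms.

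A one-parameter subgroup $\lambda$ is given by a basis and integer weights of sum zero. We choose signs so that it multiplies the coefficient $T_k(e_J)$ by $\tau^{w(J)}$. Then $m(\lambda)$ is the least weight of a nonzero coefficient of degree at least three.

If the limit exists and $m(\lambda)>0$, dividing the weights by $m(\lambda)$ gives an admissible frame. Conversely, clearing denominators in an admissible frame gives a subgroup with $m(\lambda)/\|\lambda\|\ge1/\|w\|$. The optimal subgroup of (T4) is defined over $K$, so it has an eigenbasis in $K^4$. This gives the required frame.

Since $T_2$ is nondegenerate, there is a permutation $\sigma$ with $T_2(e_i,e_{\sigma(i)})\ne0$ for every $i$. The numbers $w_i+w_{\sigma(i)}$ are nonnegative and have sum zero, so they all vanish. Thus the weights are symmetric about zero. They are not all zero, because $T_d\ne0$. ∎

Fix this frame, and put $D_i=D_{e_i}$.

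**Lemma 7.** *For all $i,j$,*
$$D_ie_j\in\operatorname{span}_K\{e_l:\ w_l\le w_j+\max(w_i,0)\}.$$

The proof adapts the principle that an optimal subgroup remains optimal for the leading term; see [RR].

*Proof.* Fix $i$, and let $Z$ be the $K$-linear map with $Ze_j=D_ie_j$. Decompose $Z=\sum_rZ_r$, where $Z_r$ raises weights by $r$. Suppose the lemma fails. Then the largest $r$ with $Z_r\ne0$ satisfies $r>\max(w_i,0)$. Put $N=Z_r$.

Let $\Theta_k$ be the part of $T_k$ of weight $m_k$. That is, $\Theta_k(e_J)=T_k(e_J)$ if $w(J)=m_k$, and $\Theta_k(e_J)=0$ otherwise. We claim that for all $k\ge2$ and all $J$,
$$\sum_\nu\Theta_k(e_{j_1},\dots,Ne_{j_\nu},\dots,e_{j_k})=0. \tag{9}$$

This is automatic unless $w(J)=m_k-r$. In that case $T_k(e_J)=0$ in $K$, by (8). Applying $D_i$ gives
$$T_{k+1}(e_i,e_J)+\sum_\nu T_k(e_{j_1},\dots,Ze_{j_\nu},\dots,e_{j_k})=0.$$
The first term vanishes by (8), since $w_i+m_k-r<m_k\le m_{k+1}$. The contributions of $Z_{r'}$ with $r'<r$ also vanish by (8). What remains is (9).

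The map $N$ is nilpotent and homogeneous, so it has a homogeneous Jordan basis. Changing basis within each weight space preserves admissibility and the forms $\Theta_k$. For the rest of the proof we may therefore assume that the frame is a union of chains
$$v_0\overset{N}\longmapsto v_1\overset{N}\longmapsto\cdots\overset{N}\longmapsto v_n\overset{N}\longmapsto0 .$$
Define a diagonal operator $h$ by $hv_j=(2j-n)v_j$ on each chain. Let $h_1,\dots,h_4$ be its diagonal entries in the frame, and put $h(J)=\sum_\nu h_{j_\nu}$. Weights increase by $r$ along each chain, so
$$\sum_jh_j=0,\qquad \sum_jw_jh_j=\frac r2\sum_jh_j^2>0. \tag{10}$$

The operators $N$ and $h$ are the raising and Cartan operators of a representation of $\mathfrak{sl}_2$. By (9), $N$ kills $\Theta_k$ in the induced representation on $k$-linear forms. So $\Theta_k$ is a sum of $h$-eigenvectors with nonnegative eigenvalues. The dual basis tensor indexed by $J$ has eigenvalue $-h(J)$. Hence
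$$\Theta_k(e_J)\ne0\quad\Longrightarrow\quad h(J)\le0.$$

Thus each of the finitely many nonzero coefficients $T_k(e_J)$ satisfies either $w(J)>m_k$, or $w(J)=m_k$ and $h(J)\le0$. The weights $w_j-\varepsilon h_j$ are therefore admissible for small rational $\varepsilon>0$. By (10), their sum of squares is smaller when $\varepsilon$ is small. This contradicts minimality. ∎

## 6. Proof of Theorem B

The Hessian determinant is $-\det\operatorname{Hess}_{x_2,x_3}\psi$ in (I), and $\operatorname{Jac}(P,Q)^2$ in (II). So it suffices to put $\phi$ into one of these two shapes. A quadratic $\phi$ has shape (I) over $\mathbb C$. Assume $d\ge3$, and use the frame of Section 5. Put
$$F_1=\langle e_4\rangle\subset F_2=\langle e_3,e_4\rangle\subset F_3=\langle e_2,e_3,e_4\rangle\subset K^4.$$

A subspace $F\subset K^4$ is *defined over* a subfield if the entries of its reduced echelon basis lie in that subfield. It is *constant* if it is defined over $\mathbb C$. A derivation $D$ satisfies $DF\subset F$ exactly when it kills these entries, because the derivative of an echelon basis vector vanishes in all leading positions.

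By (8),
$$T_2(F_2,F_2)=0\ \text{ if } b>0,\qquad T_2(F_1,F_3)=0\ \text{ if } a>b. \tag{11}$$
In particular, if $b>0$ and $F_2$ is constant, then $\phi$ is affine along a fixed plane of directions. It then has shape (II). The next lemma produces shape (I).

**Lemma 8.** *Suppose that $a>b$, that $F_3=\ker dx_1$, and that $F_1$ is spanned by a vector $e\in\mathbb C(x_1)^4$. Then $\phi$ has shape (I) in suitable linear coordinates.*

*Proof.* Put $H=\operatorname{Hess}\phi$ and $R=\mathbb C(x_1)[x_2,x_3,x_4]$. By (11), $He=\mu\,dx_1$ with $\mu\in R$. The matrix $H^{-1}$ is polynomial, and
$$e=\mu H^{-1}dx_1. \tag{12}$$
A nonzero entry of $e$ is a unit of $R$. So $\mu$ is a unit, that is, $\mu\in\mathbb C(x_1)^\times$.

For $j\ge2$ we have $\partial_j(D_e\phi)=(He)_j=0$, so $D_e\phi\in\mathbb C(x_1)$. With $e'=\partial_1e$, it follows that
$$D_{e'}\phi=\partial_1(D_e\phi)-\mu\in\mathbb C(x_1).$$
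Hence $(He')_j=0$ for $j\ge2$. Since $H$ is invertible, $e'$ is proportional to $e$. Thus $F_1$ is constant.

Keeping the coordinate $x_1$, we may now take $e=\partial_4$. Then $\partial_4\phi\in\mathbb C[x_1]$, and its derivative $\mu$ is a nonzero constant by (12). Rescaling $x_4$ gives (I). ∎

There are three cases.

**Case 1: $a=b$.** Lemma 7 gives $D_iF_2\subset F_2$ for every $i$. The $D_i$ span all $\mathbb C$-derivations of $K$, so $F_2$ is constant. We obtain (II).

**Case 2: $b=0$.** All weights in $F_3$ are nonpositive, so $T_d$ vanishes on $F_3$. The linear form defining $F_3$ therefore divides $\phi_d(z)$ in $K[z]$. The irreducible factors of $\phi_d$ over $\mathbb C$ remain irreducible over $K$. Hence $F_3$ is constant, say $F_3=\ker dx_1$.

Lemma 7 gives $D_iF_1\subset F_1$ for $i=2,3,4$. These derivations have the same $K$-span as $\partial_2,\partial_3,\partial_4$. So $F_1$ is defined over $\mathbb C(x_1)$, and Lemma 8 gives (I).

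**Case 3: $a>b>0$.** Lemma 7 gives
$$D_iF_1\subset F_2,\quad D_iF_2\subset F_3\qquad(1\le i\le4), \tag{13}$$
$$D_iF_2\subset F_2\qquad(2\le i\le4). \tag{14}$$
If $F_2$ is constant, we obtain (II). Assume it is not.

By (14), the echelon entries of $F_2$ are killed by $D_2,D_3,D_4$. By (T2), they generate a field $\mathbb C(s)$, and $\ker ds=F_3$. The derivation $\partial=(D_1s)^{-1}D_1$ acts on $\mathbb C(s)$ as $d/ds$. So the $K$-linear map
$$F_2\to K^4/F_2,\qquad v\mapsto\partial v \bmod F_2,$$
is nonzero and defined over $\mathbb C(s)$. By (13), its kernel is $F_1$ and its image is $F_3/F_2$. Thus $F_1$ and $F_3$ are also defined over $\mathbb C(s)$.

Let $\ell$ be a covector with kernel $F_3$ and one coordinate equal to $1$. Its entries lie in $\mathbb C(s)$. For $i=2,3,4$ we therefore have
$$D_i\ell=0,\qquad D_i(\ell(x))=\ell(e_i)=0 .$$
If $\ell$ were nonconstant, Lemma 1 and (13) would give $F_2=\ker\ell^0\cap\ker\ell^1$. That subspace is constant, contrary to our assumption.

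So $F_3$ is constant, say $F_3=\ker dx_1$. Then $s\in\mathbb C(x_1)$, so $F_1$ is defined over $\mathbb C(x_1)$. Lemma 8 gives (I). ∎

## 7. Proof of Theorem C

**Part 1.** In case (I),
$$\nabla\phi=(x_4+\partial_1\psi,\ \partial_2\psi,\ \partial_3\psi,\ x_1+c).$$
The two-variable Hessian conjecture holds over every field of characteristic zero [D], in particular over $\mathbb C(x_1)$. So we can recover $x_1$, then $x_2,x_3$, and then $x_4$ as rational functions of $\nabla\phi$. A birational Keller map is a polynomial automorphism [Ke], so $\nabla\phi$ is one.

In case (II), put $F=(P,Q)$, with Jacobian matrix $DF$. Then
$$\nabla\phi=(Y,F),\qquad Y=\nabla g+(DF)^{\mathsf T}\binom{x_3}{x_4}.$$
Since $\det DF\in\mathbb C^\times$, the map $x\mapsto(Y,x_1,x_2)$ is a polynomial automorphism. In these source coordinates, $\nabla\phi$ is $\mathrm{id}_{\mathbb C^2}\times F$. So $\nabla\phi$ is an automorphism exactly when $F$ is.

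Since $\deg F\le\deg\phi-1$, Theorem B shows that $\mathrm{JC}_2$ through degree $d$ implies $\mathrm{HC}_4$ through degree $d+1$. The converse follows by taking $g=0$, which is Meng's construction.

**Part 2.** Polynomial invertibility is unaffected by field extension, by uniqueness of the formal inverse. We may therefore replace $k$ by the field generated by the coefficients of $\phi$, and embed it in $\mathbb C$.

Suppose $\nabla\phi$ is not an automorphism. Over $\mathbb C$, the polynomial $\phi$ then has form (II), with $(P,Q)$ not invertible. Consider
$$\Lambda=\{v\in\mathbb C^4:\ D_v^2\phi=0\}.$$
In the coordinates of (II), it contains the plane $v_1=v_2=0$. We claim that it equals this plane.

Otherwise, take $v\in\Lambda$ with $(v_1,v_2)\neq0$, and change $x_1,x_2$ linearly so that $(v_1,v_2)=(0,1)$. The coefficients of $x_3,x_4$ in $D_v^2\phi=0$ give $\partial_2^2P=\partial_2^2Q=0$. Write
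$$P=p_1(x_1)x_2+p_0(x_1),\qquad Q=q_1(x_1)x_2+q_0(x_1).$$
The Keller condition gives $p_1'q_1=p_1q_1'$, so $p_1,q_1$ are linearly dependent over $\mathbb C$. After an invertible linear combination of $P,Q$, we have $p_1=0$ and $p_0'q_1\in\mathbb C^\times$. Then $(P,Q)$ is a triangular automorphism, a contradiction.

Thus $\Lambda$ is a plane. In the original coordinates it is cut out by equations over $k$, so it is stable under $\operatorname{Aut}(\mathbb C/k)$. Its reduced echelon basis therefore lies in $k^4$. This plane is totally isotropic for $\phi_2$, contrary to the hypothesis.

Finally, a nondegenerate form in four variables with a totally isotropic plane has square determinant. This gives the last assertion. ∎
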